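\documentclass[a4paper,11pt,reqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\ms}{\mathsf s}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Ent}{\operatorname{Ent}}

\begin{document}

\title{The large $N$ limit and phase coexistence\\ for $O(N)$-invariant $P(\Phi)_2$ fields}
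\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large $N$ limit of the two-dimensional $O(N)$-invariant Euclidean field theory with an arbitrary polynomial interaction, in infinite volume and at every coupling. The free energy converges to the minimum of an explicit effective potential, and the states approach mixtures of free fields whose masses are given by its minimizers. Every point of phase coexistence of the limiting theory persists at all large finite $N$. Two applications follow: the sextic model has a first-order transition between $O(N)$-symmetric phases, and any finite set of masses is realized by coexisting phases.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Large $N$ and polynomial interactions}

A Euclidean field with $N$ components and an $O(N)$-invariant interaction is expected to become free as $N\to\infty$, with a mass fixed by a self-consistency condition, the gap equation. (i) In physics this prediction goes back to \cite{St,Wi,CJP}. It is made for an arbitrary potential, for which the gap equation may have several solutions and the phase diagram is read off from an effective potential; see \cite{EMNZ,MZ}. (ii) For continuum fields without ultraviolet cutoff, all the proofs we know concern the quartic interaction \cite{Ku,SSZZ,SZZ1,SZZ2,DS}. There the two-dimensional gap equation has a single solution.

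We prove the prediction in two dimensions for every polynomial. We also show that the first-order transitions of the limiting theory occur at all large finite $N$.

Fix a squared bare mass $\omega>0$ and an integer $n\ge2$. Let $\cP$ be the set of real polynomials of degree $n$ with positive leading coefficient, and let $|P|$ denote the largest modulus of a coefficient of $P$. Let $\T_L=(\R/L\mathbb Z)^2$, where throughout $L$ is a multiple of $4$ and $L\ge\max(N,8)$. Write $\mu_s$ for the centred Gaussian measure on distributions on $\T_L$ with covariance $(s-\Delta)^{-1}$, and $\mu=\mu_\omega$. For $\Phi=(\Phi_1,\dots,\Phi_N)$ put $\vp=\Phi/\sqrt N$. The model and its free energy are
\begin{equation}\label{model}
\nu_{P,N,L}(d\Phi)=\frac1Z\exp\Big(-N\int_{\T_L}\wick{P(|\vp|^2)}\,dx\Big)\mu^{\otimes N}(d\Phi),
\qquad f_{N,L}(P)=-\frac{\log Z}{NL^2},
\end{equation}
with Wick ordering relative to $\mu^{\otimes N}$. The case $n=2$ is the linear sigma model.

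The volume is sent to infinity first. The functions $f_{N,L}$ are concave and locally uniformly bounded on $\cP$ (Corollary~\ref{stability}), so they converge locally uniformly along subsequences $L\to\infty$. We let $f_N$ be any such limit. A \emph{state} is a weak limit on $\mathcal S'(\R^2)^N$ of measures $\nu_{P_k,N,L_k}$ with $L_k\to\infty$ and $P_k\to P$, the fields being extended periodically. The set of states is denoted by $\cG_N(P)$. States are invariant under translations and under $O(N)$, and they are reflection positive in lines parallel to the axes.

The \emph{effective potential} is
\begin{equation}\label{U}
U_P(r)=P(r)+I(r),\qquad I(r)=\frac{\omega}{8\pi}\big(e^{-4\pi r}-1+4\pi r\big),\qquad r\in\R .
\end{equation}
To interpret it, put $\ms(r)=\omega e^{-4\pi r}$. In infinite volume, the free field with squared mass $\ms(r)$ gives $\wick{|\vp|^2}$ the mean $r$, and its entropy relative to $\mu$ is $I(r)$ per component and unit area. The equation $U_P'(r)=0$ is the gap equation $\ms(r)=\omega+2P'(r)$.

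The function $U_P$ tends to $+\infty$ at both ends, although $P$ is unbounded below when $n$ is odd. Its derivative of order $n+1$ never vanishes, so $U_P-\min U_P$ has at most $n+1$ zeros, counted with multiplicity. We list the global minimizers and their squared masses as
\[
r_1<\dots<r_q,\qquad s_i=\ms(r_i),\qquad q\le (n+1)/2 .
\]
For $g=(g_1,\dots,g_k)\in C_c^\infty(\R^2)^k$ with $k\le N$, let
\[
\widehat\nu(g)=\E_\nu\exp\Big(\mathrm i\sum_{\alpha\le k}\Phi_\alpha(g_\alpha)\Big),\qquad
\widehat\mu_s(g)=\exp\Big(-\frac12\sum_{\alpha\le k}\int_{\R^2} g_\alpha\,(s-\Delta)^{-1}g_\alpha\Big).
\]
In the next three theorems $\theta=1/(128n(n+1))$, and the constants depend on $\omega$ and $P$ but not on $N$.

\begin{theorem}[Large $N$ limit]\label{thm1}
Let $P\in\cP$. For all large $N$,
\[
|f_N(P)-\min U_P|\le CN^{-\theta}.
\]
The set $\cG_N(P)$ is not empty. For every $\nu\in\cG_N(P)$ there is a probability vector $(p_1,\dots,p_q)$ such that, for all $g$,
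\begin{equation}\label{mixture}
\Big|\widehat\nu(g)-\sum_{i=1}^qp_i\,\widehat\mu_{s_i}(g)\Big|\le C_gN^{-\theta}.
\end{equation}
The difference between any fixed Schwinger function of $\nu$ and that of the mixture tends to zero as $N\to\infty$, uniformly in $\nu$.
\end{theorem}

In particular, solutions of the gap equation that are not global minimizers do not appear in the limit. At a unique nondegenerate minimizer the estimates improve, and no convexity is needed for this.

\begin{theorem}[Bounded entropy]\label{thm2}
Suppose that $q=1$ and $U_P''(r_1)>0$. Then, for all large $N$ and uniformly in $L$,
\[
H\big(\nu_{P,N,L}\,\big|\,\mu_{s_1}^{\otimes N}\big)\le CL^2,\qquad |f_{N,L}(P)-\min U_P|\le C/N,
\]
where $H$ is relative entropy. Moreover $|\widehat\nu(g)-\widehat\mu_{s_1}(g)|\le C_gN^{-1/2}$ for every $\nu\in\cG_N(P)$.
\end{theorem}

When there are several minimizers, each of them gives a phase at finite $N$ after a small change of the lower coefficients.

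\begin{theorem}[Coexistence at finite $N$]\label{thm3}
Suppose that $q\ge2$. For all large $N$ there is $P_N\in\cP$, with $\deg(P_N-P)<q$ and $|P_N-P|\le CN^{-\theta}$, such that the following hold.
\begin{enumerate}
\item[(i)] There are $q$ distinct states $\nu^{(1)},\dots,\nu^{(q)}\in\cG_N(P_N)$ with
$|\widehat\nu^{(i)}(g)-\widehat\mu_{s_i}(g)|\le C_gN^{-\theta}$ for all $g$.
\item[(ii)] The function $u\mapsto f_N(P_N+ur)$, obtained by varying the linear coefficient, is not differentiable at $0$. Its right derivative is $r_1+O(N^{-\theta})$ and its left derivative is $r_q+O(N^{-\theta})$.
\end{enumerate}
\end{theorem}

All these states are $O(N)$-invariant. They differ in the mean of $\wick{|\vp|^2}$ and in their limiting mass. The transition already occurs for the first interaction beyond the quartic one.

\begin{corollary}[Sextic model]\label{cor1}
Let $P(r)=\lambda_3r^3+\lambda_2r^2+\lambda_1r$ with $\lambda_3>0$, and put
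\[
\lambda_2^*=\frac{3\lambda_3}{4\pi}\Big(\log\frac{3\lambda_3}{4\pi^2\omega}-1\Big).
\]
If $\lambda_2<\lambda_2^*$, then for all large $N$ there is a value of $\lambda_1$ at which two states coexist and $f_N$ is not differentiable in $\lambda_1$. The jump of the derivative has a positive limit as $N\to\infty$. If $\lambda_2>\lambda_2^*$, then Theorem~\ref{thm2} applies for every $\lambda_1$.
\end{corollary}

\begin{corollary}[Prescribed masses]\label{cor2}
Let $q\ge2$ and let $m_1,\dots,m_q$ be distinct positive numbers. For all large $N$ there is an interaction $P_N$ of degree $2q-1$ with $q$ coexisting states, which converge as $N\to\infty$ to the free fields of masses $m_1,\dots,m_q$.
\end{corollary}

Section~\ref{sec:not} fixes notation and states the standard tools. In Section~\ref{sec:enh} we replace the Wick interaction by a function of one piecewise constant scalar field, with errors that are uniform in $N$ and $L$. Section~\ref{sec:ent} bounds the entropy in terms of this field and contains the main estimate. Theorems~\ref{thm1} and~\ref{thm2} are proved in Section~\ref{sec:lim}, Theorem~\ref{thm3} in Section~\ref{sec:coex}, and the corollaries in Sections~\ref{sec:app1} and~\ref{sec:app2}. Two Gaussian computations are left to the Appendix.

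\subsection{Relation to the work of Delgadino--Smith and to earlier results}

For the quartic model, Kupiainen \cite{Ku} proved that the $1/N$ expansion of the pressure is asymptotic. Shen, Smith, Zhu and Zhu \cite{SSZZ} proved convergence to the free field on a fixed torus for large mass or small coupling; see \cite{SZZ2} for fluctuations and \cite{SZZ1} for three dimensions. The closest result to ours is that of Delgadino and Smith \cite{DS}. They treat the quartic model in infinite volume at every coupling and obtain the rate $N^{-1/2}$. For $n=2$ the hypothesis of Theorem~\ref{thm2} always holds, and we recover that rate. We do not track the dependence on the coupling, which they do. We also use their way of turning an entropy bound into a local estimate, by Talagrand's inequality and translation invariance.

In the quartic case $P$ is convex, and the comparison is with a single Gaussian measure. For higher degree $P$ may be non-convex or unbounded below. Its negative part must then be paid for by entropy, with the exact constant. We therefore compare with Gaussian measures whose mass depends on the position and on the configuration. The same comparison charges for spatial changes of the mass, and this supplies the Peierls condition for Theorem~\ref{thm3}.

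Two further techniques are borrowed. Deuschel, Friz, Maurelli and Slowik \cite{DFMS} adjoin to a family of independent copies the singular products between different copies, and approximate these on the exponential scale. They do so for iterated integrals of Brownian particles; Section~\ref{sec:enh} does it for Wick products. Their estimates use exponential moments, which our products lack. We instead write the field as a Gaussian plus an $H^1$ shift and absorb the errors into the term of highest degree, as Barashkov and Gubinelli \cite{BG} do for one component.

Phase coexistence for scalar $P(\Phi)_2$ fields is classical \cite{GJS,Ga,Im,BI}. It is obtained there from deep, well separated wells of the classical potential. On the lattice, first-order transitions without symmetry breaking in nonlinear $O(N)$ spin models were found at $N=\infty$ in \cite{CP}, and proved for sufficiently nonlinear interactions in \cite{vES}. Our passage from chessboard estimates to coexistence follows the scheme of Koteck\'y and Shlosman \cite{KS}.

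We do not prove uniqueness, extremality or rotation invariance of the states, nor a mass gap at finite $N$. No attempt is made to optimize $\theta$.

\section{Basic notation and results on Gaussian fields}\label{sec:not}

Constants $C$ may depend on $\omega$, $n$ and the polynomial under discussion. They do not depend on $N$, $L$, the dyadic levels or the measure $\nu$. For a random field $X$ on $\T_L$ we put
\[
\av X=L^{-2}\int_{\T_L}\E X(x)\,dx,\qquad \|X\|_p=\av{|X|^p}^{1/p}.
\]
We abbreviate $L^{-2}\E\int\wick{Q(|\vp|^2)}\,dx$ to $\av{\wick Q}$. Tensors over $\R^N$ carry the Euclidean norm and scalar product.

Let $\Pi_j$, $j\ge0$, denote averaging over the dyadic squares of side $2^{-j}$, called squares of level $j$. We write $\vp_j=\Pi_j\vp$, and likewise for other fields. Under $\mu$, the variance $\tau_j$ of $\Pi_j\Phi_1(x)$ does not depend on $x$, and $\tau_j\le C(1+j)$. Wick ordering at level $j$ is the operator $\exp(-\frac{\tau_j}{2N}\Delta_{\R^N})$ on polynomials in $\vp_j(x)$. Since $\Delta_{\R^N}|y|^{2k}=2k(N+2k-2)|y|^{2k-2}$,
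\begin{equation}\label{laguerre}
\exp\Big(-\frac{\tau}{2N}\Delta_{\R^N}\Big)|y|^{2k}
=\sum_{l=0}^k\binom kl(-\tau)^l|y|^{2(k-l)}\prod_{m=1}^l\Big(1+\frac{2(k-m)}N\Big).
\end{equation}
Tested against a dyadic step function, $\wick{|\vp_j|^{2k}}$ converges to the usual Wick power $\wick{|\vp|^{2k}}$ in every $L^p(\mu^{\otimes N})$, $p<\infty$. We shall use the two scalar fields
\[
\rho_J=|\vp_J|^2-\tau_J\ \ge-\tau_J,\qquad \sigma_J=\Pi_J\wick{|\vp|^2}=\lim_{K\to\infty}\Pi_J\rho_K .
\]

Call a probability measure $\nu$ \emph{admissible} if it has a density in $L^2(\mu^{\otimes N})$. For such $\nu$ let
\[
h=h(\nu)=\frac{H(\nu\,|\,\mu^{\otimes N})}{NL^2},\qquad F_P(\nu)=h+\av{\wick P}.
\]
Once $Z<\infty$ is known, the definition \eqref{model} gives
\begin{equation}\label{gibbs}
F_P(\nu)=f_{N,L}(P)+\frac{H(\nu\,|\,\nu_{P,N,L})}{NL^2}.
\end{equation}

We need Gaussian measures with a variable mass. In the next two statements $s$ is a bounded measurable function on $\T_L$ with $\inf s>0$, and $\mu_s$ has covariance $(s-\Delta)^{-1}$. We write $G=(\omega-\Delta)^{-1}$.

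\begin{prop}[{\cite[Section 9.3]{GJ}}]\label{gauss}
One has $d\mu_s/d\mu=\exp\big(-\frac12\int(s-\omega)\wick{\Phi_1^2}\,dx-\cL[s]\big)$, where
$\cL[s]=-\frac12\log\det_2\big(1+G^{1/2}(s-\omega)G^{1/2}\big)$.
\end{prop}

\begin{theorem}[Talagrand's inequality \cite{Ta,FU}]\label{talagrand}
If $H(\nu\,|\,\mu_s^{\otimes N})<\infty$, there is a coupling of $\Phi\sim\nu$ and $W\sim\mu_s^{\otimes N}$ with
\[
\E\int\big(|\nabla(\Phi-W)|^2+s|\Phi-W|^2\big)\,dx\le2H(\nu\,|\,\mu_s^{\otimes N}).
\]
\end{theorem}

We also use hypercontractivity \cite{Ja} in the following form. If $X$ is a polynomial of degree at most $m$ in a Gaussian field, with values in a Euclidean space, then $(\E|X|^p)^{1/p}\le C_{p,m}\E|X|$. The constant does not depend on the dimension.

The measure $\mu$ is reflection positive for the reflections of $\T_L$ in lines parallel to the axes. The interaction is the sum of its integral over one half of the torus and the reflected integral, so $\nu_{P,N,L}$ is reflection positive too. This has the following standard consequence.

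\begin{theorem}[Chessboard estimate \cite{FILS}, {\cite[Theorem 5.8]{Bi}}]\label{chess}
Tile $\T_L$ by $m$ translates $B$ of a rectangle $B_0$, an even number in each direction. Let $\vartheta_B$ carry $B_0$ to $B$ by successive reflections in the sides of the tiles. If the $Y_B$ are nonnegative functions of the field in $B_0$, then under $\nu_{P,N,L}$
\[
\E\prod_B\vartheta_BY_B\le\prod_B\Big(\E\prod_{B'}\vartheta_{B'}Y_B\Big)^{1/m}.
\]
\end{theorem}

\section{The enhanced field and approximation of the interaction}\label{sec:enh}

The aim of this section is to replace $\wick{P(|\vp|^2)}$ by $P(\rho_J)$. Let $\nu$ be admissible, and take the coupling of Theorem~\ref{talagrand} with $s=\omega$. Put $w=W/\sqrt N$ and $z=\vp-w$, so that
\begin{equation}\label{z}
\av{|\nabla z|^2+\omega|z|^2}\le2h .
\end{equation}
No independence between $w$ and $z$ is assumed. By Jensen's inequality $M_K=\av{|z_K|^{2n}}$ increases with $K$; call its limit $M$. Define
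\[
\bar h=h+\frac1N,\qquad \cE=\bar h+M,\qquad
\Gamma=\min\Big\{\bar h^{\frac1{2n}}\cE^{1-\frac1{2n}},\ (1+\cE)^{1-\frac1{2n^2}}\Big\}\le\cE .
\]
The second expression in $\Gamma$ will give stability, and the first is needed for Theorem~\ref{thm2}.

\begin{prop}\label{approx}
One has $M<\infty$, and the following hold for all $J\ge1$.
\begin{enumerate}
\item[(i)] $|\av{\wick{|\vp|^2}}|\le C(h^{1/2}+\Gamma)$, and
$|\av{\wick{|\vp|^{2k}}}-M\mathbf 1_{k=n}|\le C\Gamma$ for $2\le k\le n$.
\item[(ii)] Let $\ve=C\big(2^{-J/(4n)}\cE+J^n(1+\cE)/N\big)$. Then
\[
\av{\wick{|\vp|^{2n}}}\ge\av{\rho_J^n}-\ve,\qquad
|\av{\wick{|\vp|^{2k}}}-\av{\rho_J^k}|\le\ve\quad(2\le k<n).
\]
\item[(iii)] Let $\zeta=N^{-1/2}+2^{-J}h^{1/2}$. For every bounded random field $v$ that is constant on the squares of level $J$,
\[
|\av{v(\sigma_J-\rho_J)}|\le CJ^n\zeta\,\big(\|v\|_2+\zeta\|v\|_\infty\big).
\]
\end{enumerate}
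\end{prop}

We enhance $w$ by the Wick products between its components. For integers $a,b,c\ge0$ with $a+b+c\le n$, put
\[
\Xi_K^{b,c}=\wick{w_K^{\otimes b}|w_K|^{2c}},\qquad R^{a,b}(z)=|z|^{2a}z^{\otimes b},\qquad d=2a+b .
\]
Wick ordering commutes with translations of $\R^N$. Hence we have the polynomial identity
\begin{equation}\label{expand}
\wick{|\vp_K|^{2k}}=\sum_{a+b+c=k}\frac{2^bk!}{a!\,b!\,c!}\ \Xi_K^{b,c}\cdot R^{a,b}(z_K).
\end{equation}
The only term with $d=2n$ is $|z_K|^{2n}$. The term with $d=0$ has mean zero. We drop the superscripts when they are fixed.

The tensors $\Xi$ are of order one, and their norms concentrate when $N$ is large. The precise statement is proved in the Appendix.

\begin{lemma}\label{chaos}
There is $C$ with the following property. Let either
\[
\Theta=\Xi_K,\quad j\le K,\quad \beta_j=C(1+j)^n,
\]
or
\[
\Theta=\Xi_K-\Xi_J,\quad j\le J\le K,\quad \beta_j=C(1+j)^n2^{-(J-j)/6}.
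\]
Then $X=|\Pi_j\Theta(x)|/\beta_j$ satisfies $\E X^2\le N^{-c}$, and $\E[X^p\mathbf 1_{X>2}]\le C_p/N$ for every $p\ge1$.
\end{lemma}

Set $z_{-1}=0$ and $\delta_jR=R(z_j)-R(z_{j-1})$. This field is constant on the squares of level $j$, so for $d\ge1$
\begin{equation}\label{telescope}
\av{\Theta\cdot R(z_K)}=\sum_{j=0}^K\av{\Pi_j\Theta\cdot\delta_jR}.
\end{equation}
Let $\cE_K$ and $\Gamma_K$ be defined as $\cE$ and $\Gamma$, with $M_K$ in place of $M$. They are finite, because $\vp_K$ and $w_K$ have all moments.

\begin{lemma}\label{pairing}
Suppose that $2\le d\le2n-1$, or that $d=1$ and $c\ge1$. In both cases of Lemma~\ref{chaos},
\[
|\av{\Pi_j\Theta\cdot\delta_jR}|\le C\beta_j2^{-j/n}\Gamma_K .
\]
\end{lemma}

\begin{proof}
Put $y=|z_j-z_{j-1}|$ and $u=|z_j|+|z_{j-1}|\ge y$. By \eqref{z}, the Poincar\'e inequality on squares and Jensen's inequality,
\begin{equation}\label{poincare}
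\av{y^2}\le C4^{-j}h,\qquad \av{u^2}\le Ch,\qquad \av{u^{2n}}\le CM_K .
\end{equation}
If $d=1$, then $|\delta_jR|=y$. The Cauchy--Schwarz inequality gives the bound $C\beta_j2^{-j}N^{-1/2}h^{1/2}$, and $N^{-1/2}h^{1/2}\le\Gamma_K$.

Let $d\ge2$. The map $R$ is the diagonal of a $d$-linear map of norm one. Therefore
\[
|\delta_jR|\le d\,u^{d-1}y\le d\,u^{d-1/n}y^{1/n}.
\]
Put $p=2n/(2n-1)$ and $d'=p(d-1/n)$, and note that $2\le d'<2n$. H\"older's inequality and \eqref{poincare} give
\[
|\av{\Pi_j\Theta\cdot\delta_jR}|\le C\beta_j2^{-j/n}h^{1/(2n)}\av{X^pu^{d'}}^{1/p}.
\]
We estimate the last factor in two ways. By Young's inequality, for some $p'<\infty$,
\[
X^pu^{d'}\le C(u^2+u^{2n})+X^{p'}\mathbf 1_{X>2}.
\]
Thus $\av{X^pu^{d'}}\le C\cE_K$, which gives the first expression in $\Gamma_K$. By H\"older's inequality we also have $\av{X^pu^{d'}}\le CM_K^{d'/(2n)}$. This gives the second expression, since $(1+d-1/n)/(2n)\le1-1/(2n^2)$.
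\end{proof}

\begin{proof}[Proof of Proposition~\ref{approx}]
\textsc{First step}: part (i). For $k\ge2$, each term of \eqref{expand} with $1\le d\le 2n-1$ satisfies the hypothesis of Lemma~\ref{pairing}. Summing over $j$ in \eqref{telescope} gives
\[
\big|\av{\wick{|\vp_K|^{2k}}}-M_K\mathbf 1_{k=n}\big|\le C\Gamma_K .
\]
For $k=1$ the same argument covers every term except $2w_K\cdot z_K$. By \eqref{telescope}, \eqref{poincare} and Cauchy--Schwarz, that term contributes at most $Ch^{1/2}$.

Since $\nu$ is admissible, $\av{\wick{|\vp_K|^{2k}}}$ converges to $\av{\wick{|\vp|^{2k}}}$. As $\Gamma_K$ grows sublinearly in $M_K$, the case $k=n$ shows that $M<\infty$. Letting $K\to\infty$ proves (i).

\textsc{Second step}: part (ii). Let $k\ge2$ and $K\ge J$. For a term of \eqref{expand} with $1\le d\le2n-1$,
\[
\av{\Xi_K\cdot R(z_K)}-\av{\Xi_J\cdot R(z_J)}
=\sum_{j\le J}\av{\Pi_j(\Xi_K-\Xi_J)\cdot\delta_jR}+\sum_{J<j\le K}\av{\Pi_j\Xi_K\cdot\delta_jR}.
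\]
By Lemma~\ref{pairing} and $1/6\ge1/(3n)$, its modulus is at most
\[
C\cE\Big(\sum_{j\le J}(1+j)^n2^{-j/n-(J-j)/6}+\sum_{j>J}(1+j)^n2^{-j/n}\Big)\le C2^{-J/(4n)}\cE .
\]
The term with $d=2n$ contributes $M_K-M_J\ge0$. Next, \eqref{laguerre} gives
\[
\big|\wick{|\vp_J|^{2k}}-\rho_J^k\big|\le CN^{-1}(\tau_J+|\vp_J|^2)^k .
\]
The mean of the right side is at most $CJ^n(1+\cE)/N$, because $\av{|w_J|^{2n}}\le C\tau_J^n$. Letting $K\to\infty$ proves (ii).

\textsc{Third step}: part (iii). Since $v$ is constant on the squares of level $J$,
\[
\av{v(\rho_K-\rho_J)}=\av{v\,\Pi_J(\Xi_K^{0,1}-\Xi_J^{0,1})}
+2\sum_{J<j\le K}\av{v\,w_j\cdot(z_j-z_{j-1})}+\av{v|z_K-z_J|^2}.
\]
By Lemma~\ref{chaos} the first term is at most $CJ^nN^{-1/2}\|v\|_2$ in modulus. The same lemma, applied to $w_j=\Pi_j\Xi_K^{1,0}$, gives $\|vw_j\|_2\le Cj^n(\|v\|_2+N^{-1/2}\|v\|_\infty)$. By \eqref{poincare} the sum is therefore bounded by
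\[
CJ^n2^{-J}h^{1/2}\big(\|v\|_2+N^{-1/2}\|v\|_\infty\big).
\]
The last term is at most $C4^{-J}h\|v\|_\infty$ in modulus. Let $K\to\infty$.
\end{proof}

\begin{corollary}\label{stability}
Locally uniformly in $P\in\cP$, and for every polynomial $Q$ of degree at most $n$,
\[
F_P(\nu)\ge C^{-1}\cE-C,\qquad |\av{\wick Q}|\le C|Q|(1+\cE).
\]
The measure $\nu_{P,N,L}$ is well defined and admissible, and $-C\le f_{N,L}(P)\le P(0)$.
\end{corollary}

\begin{proof}
The two displayed bounds follow from Proposition~\ref{approx}(i), using the second expression in $\Gamma$. Let $V_m=\max(\int\wick{P(|\vp|^2)}\,dx,-m)$, and let $\nu$ be proportional to $e^{-NV_m}\mu^{\otimes N}$. This measure has a bounded density, and
\[
-\log\E_{\mu^{\otimes N}}e^{-NV_m}=H(\nu\,|\,\mu^{\otimes N})+N\E_\nu V_m\ge NL^2F_P(\nu)\ge-CNL^2 .
\]
Letting $m\to\infty$ gives $Z\le e^{CNL^2}$. The same bound for $2P$ gives admissibility. The upper bound on $f_{N,L}$ is Jensen's inequality.
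\end{proof}

\section{Entropy and the local mass}\label{sec:ent}

We now bound $h$ from below in terms of $\rho_J$. The tangent to $I$ at $u$ is
\[
T_u(r)=I(u)+I'(u)(r-u)=-\tfrac12(s-\omega)r-\Lambda(s),\qquad s=\ms(u),
\]
where
\[
\Lambda(s)=\frac1{8\pi}\Big(s\log\frac s\omega-s+\omega\Big).
\]
We shall choose $u$ separately in each square of level $J$, as a function of the configuration. The resulting Gaussian measures have to be compared with those of constant mass.

\subsection{Gaussian measures with variable mass}

For a function $s$ on $\T_L$ let
\[
D(s)=L^{-2}\int_{\T_L}\int_{|y|\le3}|s(x+y)-s(x)|^2\,dy\,dx .
\]
The following lemma is a Golden--Thompson inequality with a remainder. It is proved in the Appendix.

\begin{lemma}\label{GT}
Let $0<s_-\le s(x)\le s_+<\infty$. Then
\[
L^{-2}\cL[s]\le L^{-2}\int\Lambda(s(x))\,dx+\frac CN\|s-\omega\|_\infty^2-\frac{D(s)}{C_1},
\]
where $C$ depends only on $\omega,s_-$, and $C_1$ only on $s_+$. If $s=\ms(r)$ is constant, then $L^{-2}\cL[s]=\Lambda(s)+O(1/N)$, and the kernel of $(s-\Delta)^{-1}-G$ equals $r+O(1/N)$ on the diagonal. Both errors are locally uniform in $r$.
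\end{lemma}

The case of constant mass gives the upper bound on the free energy.

\begin{lemma}\label{change}
Locally uniformly in $P\in\cP$ and $r\in\R$, the following holds. The measure $\nu_{P,N,L}$ and its partition function coincide with those of the model with squared bare mass $\ms(r)$ and a polynomial $\widetilde P\in\cP$ such that
\[
\big|\widetilde P-(P+T_r)(r+\cdot)\big|\le C/N .
\]
In particular $f_{N,L}(P)\le U_P(r)+C/N$.
\end{lemma}

\begin{proof}
By Proposition~\ref{gauss} and Lemma~\ref{GT}, changing the reference measure to $\mu_{\ms(r)}^{\otimes N}$ adds $T_r+O(1/N)$ to $P$. Changing the Wick ordering then applies the operator \eqref{laguerre}, with $-\tau$ equal to the difference of the two covariances on the diagonal. This is $r+O(1/N)$, so the operator translates the polynomial by $r$, up to $O(1/N)$. Finally $f_{N,L}(P)\le\widetilde P(0)$ by Jensen's inequality.
\end{proof}

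Let $u$ be a random function on $\T_L$ that is determined by $\Phi$, is constant on the squares of level $J$, and has finitely many possible values. Put $s=\ms(u)$. Let $\Ent(u)$ be the Shannon entropy of $u$ under $\nu$, let $\nu_u$ be $\nu$ conditioned on $u$, and define
\begin{equation}\label{cH}
\cH=\frac1{NL^2}\sum_u\nu(u)\,H\big(\nu_u\,\big|\,\mu_{s}^{\otimes N}\big)\ge0 .
\end{equation}

\begin{lemma}\label{decomp}
If $s_-\le s\le s_+$, then, with the constants of Lemma~\ref{GT},
\[
h+\frac{\Ent(u)}{NL^2}\ge\av{T_u(\sigma_J)}+\cH+\frac{\E D(s)}{C_1}-\frac CN\|s-\omega\|_\infty^2 .
\]
\end{lemma}

\begin{proof}
The measures $\nu_u$ are normalized restrictions of $\nu$ to disjoint events. Hence
\[
H(\nu\,|\,\mu^{\otimes N})+\Ent(u)=\sum_u\nu(u)H(\nu_u\,|\,\mu^{\otimes N}).
\]
By Proposition~\ref{gauss},
\[
H(\nu_u\,|\,\mu^{\otimes N})=H(\nu_u\,|\,\mu_s^{\otimes N})-\frac N2\E_{\nu_u}\int(s-\omega)\sigma_J\,dx-N\cL[s].
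\]
Now apply Lemma~\ref{GT}.
\end{proof}

Fix $u_+\ge1$, and for $J\ge2$ put $u_-=-\frac{n+1}{4\pi}\log J$. Given $r\in\R$, truncate it to $[u_-,u_+]$ and round the result towards zero to a point $u(r)$ of $N^{-1/2}\mathbb Z$. Define $I_J(r)=T_{u(r)}(r)$. For all sufficiently large $J$,
\begin{equation}\label{IJ}
\begin{aligned}
I_J(r)&\ge I(u(r))\ge0 &&\text{for all } r,\\
I_J(r)&\ge I(r)-CJ^{n+1}/N &&\text{for } u_-\le r\le u_+,\\
I_J(r)&\ge C^{-1}J^{n+1} &&\text{for } r\le u_- .
\end{aligned}
\end{equation}
The first line holds because $I'(u(r))(r-u(r))\ge0$. The second holds because $I''\le CJ^{n+1}$ on $[u_-,u_+]$, and the third follows from the first. The third line is what controls a polynomial that is unbounded below, since $|P(r)|\le CJ^n$ on $[-\tau_J,0]$.

\begin{prop}\label{entropy}
For every admissible $\nu$, all sufficiently large $J$ and all $\kappa\in(0,1)$,
\[
(1-\kappa)\av{I_J(\rho_J)}\le h+\frac C\kappa\Big(2^{-J}h+\frac{16^J}N\Big).
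\]
The constant depends only on $\omega$, $n$ and $u_+$.
\end{prop}

\begin{proof}
Apply Lemma~\ref{decomp} with $u=u(\rho_J)$, and discard the terms $\cH$ and $\E D(s)$. Put $v=s-\omega$ and $\mathcal I=\av{I(u)}$. On $[u_-,u_+]$ we have
\[
u^2\le CI(u),\qquad v^2\le CJ^{n+1}I(u),\qquad |v|\le CJ^{n+1}.
\]
By Proposition~\ref{approx}(iii) and Young's inequality,
\[
|\av{T_u(\sigma_J)}-\av{I_J(\rho_J)}|=\tfrac12|\av{v(\sigma_J-\rho_J)}|\le\frac\kappa2\mathcal I+\frac C\kappa J^{3n+1}\zeta^2 .
\]
An integer-valued variable $Y$ satisfies $\Ent(Y)\le\E|Y|+\log\sum_{k\in\mathbb Z}e^{-|k|}\le\E|Y|+1$. Apply this to $\sqrt Nu$ in each of the $4^JL^2$ squares and use subadditivity:
\[
\frac{\Ent(u)}{NL^2}\le4^J\Big(\frac{\av{|u|}}{\sqrt N}+\frac1N\Big)\le\frac\kappa2\mathcal I+\frac C\kappa\frac{16^J}N .
\]
Both $J^{3n+1}\zeta^2$ and $\|v\|_\infty^2/N$ are at most $C(2^{-J}h+16^J/N)$. Since $\mathcal I\le\av{I_J(\rho_J)}$ by \eqref{IJ}, the claim follows.
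\end{proof}

\subsection{The main estimate}

Fix $P\in\cP$ and write $U=U_P$. Except in the proof of Theorem~\ref{thm2}, we take from now on
\[
16^J\le\sqrt N<16^{J+1},\qquad \ve_N=N^{-1/(32n)},\qquad \gamma=\frac1{n+1}.
\]
Then $2^{-J/(4n)}\le C\ve_N$. The \emph{label} $\ell(x)\in\{1,\dots,q\}$ is the index of the minimizer nearest to $\rho_J(x)$; ties go to the smaller index. Put
\[
S(x)=s_{\ell(x)},\qquad p_i(\nu)=\av{\mathbf 1_{\ell=i}},
\]
and let $\cH$ be the quantity \eqref{cH} for $u=r_\ell$.

\begin{theorem}\label{main}
There are $\delta_0>0$ and $C$ such that the following hold for all large $N$.
\begin{enumerate}
\item[(a)] Every admissible $\nu$ satisfies $F_P(\nu)\ge\min U-C\ve_N$.
\item[(b)] Let $\ve_N\le\delta\le\delta_0$, let $P'\in\cP$ with $|P'-P|\le\delta$, and let $\nu$ be $\nu_{P',N,L}$ conditioned on an event of probability at least $e^{-\delta NL^2}$. Then
\[
\cH+\E D(S)\le C\delta^\gamma,
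\]
and every polynomial $Q$ of degree less than $n$ satisfies
\[
\Big|\av{\wick Q}-\sum_ip_i(\nu)Q(r_i)\Big|\le C|Q|\delta^\gamma .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\textsc{First step}: the lower bound. We may assume $F_P(\nu)\le\min U+1$. Then $\cE\le C$ by Corollary~\ref{stability}. Proposition~\ref{approx}(ii), together with (iii) for $v=1$, gives
\begin{equation}\label{PQ}
\av{\wick P}\ge\av{P(\rho_J)}-C\ve_N,\qquad
|\av{\wick Q}-\av{Q(\rho_J)}|\le C|Q|\ve_N\quad(\deg Q<n).
\end{equation}
Let $\mathsf d(r)=\min_i|r-r_i|$ and $\chi=\min(\mathsf d^{\,n},\mathsf d^{\,n+1})$. The zeros of $U-\min U$ have order at most $n+1$, and $U$ grows at least like $|r|^n$ at both ends. Hence $U\ge\min U+C^{-1}\chi$ on $\R$. Choose $u_+$ so large that $P\ge\min U+C^{-1}\chi$ on $[u_+,\infty)$. Treating the three ranges by \eqref{IJ}, we obtain for large $N$
\[
P+I_J\ge\min U+C^{-1}\chi-CJ^{n+1}/N\qquad\text{on }[-\tau_J,\infty).
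\]
Proposition~\ref{entropy} with $\kappa=1/2$ gives $\av{I_J(\rho_J)}\le C$. Applying it again with $\kappa=2^{-J/2}$ gives $h\ge\av{I_J(\rho_J)}-C\ve_N$. Therefore
\begin{equation}\label{chi}
F_P(\nu)\ge\min U+C^{-1}\av{\chi(\rho_J)}-C\ve_N,
\end{equation}
which proves (a).

\textsc{Second step}: concentration near the minimizers. Let $\nu$ be as in (b). It is admissible. By \eqref{gibbs} and Lemma~\ref{change},
\[
F_{P'}(\nu)\le f_{N,L}(P')+\delta\le\min U+C\delta .
\]
Corollary~\ref{stability} gives $\cE\le C$, and then
\begin{equation}\label{near}
F_P(\nu)\le\min U+C\delta .
\end{equation}
For small $\delta_0$ the first step applies, and \eqref{chi} gives $\av{\chi(\rho_J)}\le C\delta$. Since $\mathsf d+\mathsf d^{\,n}\le2(\chi^\gamma+\chi)$, Jensen's inequality yields
\[
\av{\mathsf d(\rho_J)+\mathsf d(\rho_J)^n}\le C\delta^\gamma .
\]
Expanding about $r_\ell$, we find for every polynomial $Q$ of degree at most $n$ that
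\begin{equation}\label{taylor}
\av{|Q(\rho_J)-Q(r_\ell)|}\le C|Q|\delta^\gamma .
\end{equation}
With \eqref{PQ}, this proves the last assertion of (b).

\textsc{Conclusion}. Apply Lemma~\ref{decomp} with $u=r_\ell$. Here $S$ lies in a fixed compact set, and $\Ent(u)\le4^JL^2\log q$. Proposition~\ref{approx}(iii) allows us to replace $\sigma_J$ by $\rho_J$ at the cost $C\ve_N$. Adding \eqref{PQ} gives
\[
F_P(\nu)\ge\av{(P+T_{r_\ell})(\rho_J)}+\cH+C^{-1}\E D(S)-C\ve_N .
\]
Each polynomial $P+T_{r_i}$ takes the value $\min U$ at $r_i$. By \eqref{taylor}, applied to each of them, the first term is at least $\min U-C\delta^\gamma$. Comparison with \eqref{near} finishes the proof.
\end{proof}

\section{The large $N$ limit}\label{sec:lim}

\subsection{Convergence to a mixture of free fields}

Two lemmas turn Theorem~\ref{main} into statements about the field. The first gives tightness.

\begin{lemma}\label{moments}
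Under $\nu_{P,N,L}$, locally uniformly in $P$, every Schwartz function $g$ and every $p\ge1$ satisfy
\[
\big(\E|\Phi_\alpha(g)|^p\big)^{1/p}\le C_p\sum_B\|g\|_{L^2(B)},
\]
where $B$ runs over the unit squares of $\R^2$.
\end{lemma}

\begin{proof}
It suffices to treat a function $g$ supported in one unit square, with $\|g\|_{L^2}\le1$. Let $g_B$ be its reflected copies on the torus, and put $Y=L^{-2}\sum_B|\vp(g_B)|^2$. For any admissible $\nu$ we have $\E_\nu Y\le2/\omega+2\av{|z|^2}\le C(1+\cE)$.

Take $\nu$ proportional to $e^{\kappa NL^2(Y\wedge m)}\nu_{P,N,L}$. By \eqref{gibbs} and Corollary~\ref{stability}, for a small fixed $\kappa>0$,
\[
\frac1{NL^2}\log\E_{\nu_{P,N,L}}e^{\kappa NL^2(Y\wedge m)}=\kappa\,\E_\nu(Y\wedge m)-F_P(\nu)+f_{N,L}(P)\le C .
\]
Let $m\to\infty$. Theorem~\ref{chess} then gives $\E e^{\kappa N|\vp(g)|^2}\le e^{CN}$, and so $\E e^{\kappa|\vp(g)|^2}\le e^C$ by Jensen's inequality. The vector $\Phi(g)\in\R^N$ has a rotation invariant law. Hence $\E\Phi_\alpha(g)^{2k}\le(2k-1)!!\,\E|\vp(g)|^{2k}$, and the claim follows.
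\end{proof}

\begin{lemma}\label{gaussapprox}
Let $\nu=\nu_{P',N,L}$, with $P'$ and $\delta$ as in Theorem~\ref{main}(b). Then
\[
\Big|\widehat\nu(g)-\sum_ip_i(\nu)\,\widehat\mu_{s_i}(g)\Big|\le C_g\delta^{\gamma/2}+o(1),
\]
where $o(1)\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Condition on $S$ and apply Theorem~\ref{talagrand}. This produces a triple $(S,\Phi,W)$ in which $W$ has conditional law $\mu_S^{\otimes N}$ given $S$. Apply to the whole triple an independent uniform translation of $\T_L$ and an independent uniform permutation of the components. The law of $\Phi$ is still $\nu$, and $W$ still has conditional law $\mu_S^{\otimes N}$. The triple is now stationary and exchangeable, $\mathbb P(S(0)=s_i)=p_i(\nu)$, and
\begin{equation}\label{pointwise}
\E|\Phi_\alpha(x)-W_\alpha(x)|^2\le C\cH\le C\delta^\gamma .
\end{equation}
Thus replacing $\Phi$ by $W$ changes $\widehat\nu(g)$ by at most $C_g\delta^{\gamma/2}$.

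The function $\pi(y)=\mathbb P(S(y)\ne S(0))$ is even and subadditive, and
\[
\int_{|y|\le3}\pi(y)\,dy\le C\,\E D(S)\le C\delta^\gamma .
\]
Averaging $\pi(y)\le\pi(y')+\pi(y-y')$ over $|y'|\le1$ gives $\pi(y)\le C\delta^\gamma$ for $|y|\le2$. Subadditivity then gives $\pi(y)\le C(1+|y|)\delta^\gamma$ for all $y$, where $|y|$ is the distance to $0$ on the torus.

The kernels of $(S-\Delta)^{-1}$ and $(S(0)-\Delta)^{-1}$ are nonnegative and bounded by that of $(s_q-\Delta)^{-1}$. By the resolvent identity,
\[
\E\Big|\int g_\alpha\big[(S-\Delta)^{-1}-(S(0)-\Delta)^{-1}\big]g_\alpha\Big|
\le C\int\pi(y)\big((s_q-\Delta)^{-1}|g_\alpha|\big)(y)^2\,dy\le C_g\delta^\gamma .
\]
The last step uses the exponential decay of $(s_q-\Delta)^{-1}|g_\alpha|$, which is uniform in $L$. So $S$ may be replaced by the constant $S(0)$. Finally, the torus covariances of constant mass converge to the planar ones as $L\to\infty$.
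\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Lemma~\ref{change} and Theorem~\ref{main}(a) give
\[
\min U-C\ve_N\le f_{N,L}(P)\le\min U+C/N .
\]
Lemma~\ref{moments} bounds second moments by a continuous Schwartz seminorm. This gives tightness on $\mathcal S'(\R^2)^N$, so states exist.

Let $\nu$ be the limit of $\nu_{P_k,N,L_k}$. For large $k$ we have $|P_k-P|\le\ve_N$. Apply Lemma~\ref{gaussapprox} with $\delta=\ve_N$, and pass to a subsequence along which the weights $p_i$ converge. This proves \eqref{mixture}.

The bounds of Lemma~\ref{moments} pass to states and are uniform in $N$. Along any sequence of states with $N\to\infty$ and convergent weights, \eqref{mixture} gives convergence in law of any finitely many $\Phi_\alpha(g_\alpha)$. The moments then converge by uniform integrability. Compactness of the set of weights gives the last assertion.
\end{proof}

\subsection{Bounded entropy at a nondegenerate minimum}

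Here $J$ will be a large constant, independent of $N$.

\begin{proof}[Proof of Theorem~\ref{thm2}]
To cover all states, we treat $\nu=\nu_{P',N,L}$ for any $P'\in\cP$ with $|P'-P|\le1/N$.

\textsc{First step}: centring. Apply Lemma~\ref{change} with $r=r_1$. For the rest of the proof the squared bare mass is $s_1$, and $I$, $h$, $\cE$, $F$ refer to it. The polynomial becomes $\min U+P_*+O(1/N)$, where
\[
P_*(y)=(P+T_{r_1})(r_1+y)-\min U
\]
is formed with the original tangent. We have $P_*(0)=P_*'(0)=0$. A direct computation from \eqref{U} gives $P_*(y)+I(y)=U(r_1+y)-\min U$ for the new function $I$. Since $f_{N,L}(P')\le\min U+C/N$, Corollary~\ref{stability} gives $\cE\le C$, and then
\begin{equation}\label{Fstar}
F_{P_*}(\nu)=f_{N,L}(P')-\min U+O(1/N)\le C/N .
\end{equation}
The polynomial $P_*$ has no constant or linear term. So Proposition~\ref{approx}(i) and \eqref{Fstar} give
\[
\cE\le C\bar h+C\bar h^{1/(2n)}\cE^{1-1/(2n)},
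\]
whence $\cE\le C\bar h$.

\textsc{Second step}: absorbing the interaction. The ratio $(P_*+I)/I$ is positive away from $0$ because the minimizer is unique. It has a positive limit at $0$ by nondegeneracy, and it tends to $1$ at $-\infty$ and to $+\infty$ at $+\infty$. Hence there is $\kappa\in(0,1/4]$ with $P_*+(1-2\kappa)I\ge0$ on $\R$. Choose $u_+$ so that $P_*\ge0$ on $[u_+,\infty)$. For large $J$, \eqref{IJ} gives
\[
P_*+(1-2\kappa)I_J\ge-CJ^{n+1}/N\qquad\text{on }[-\tau_J,\infty).
\]
Now use Proposition~\ref{approx}(ii), then Proposition~\ref{entropy} and $1-2\kappa\le(1-\kappa)^2$:
\[
F_{P_*}(\nu)\ge h-(1-2\kappa)\av{I_J(\rho_J)}-C2^{-J/(4n)}h-\frac{C_J}N
\ge\kappa h-C2^{-J/(4n)}h-\frac{C_J}N .
\]
Here $C$ does not depend on $J$. Fix $J$ so that $C2^{-J/(4n)}\le\kappa/2$.

\textsc{Conclusion}. Comparison with \eqref{Fstar} gives $h\le C/N$ and $|f_{N,L}(P')-\min U|\le C/N$. The first of these is the entropy bound. Theorem~\ref{talagrand}, followed by the symmetrization used for \eqref{pointwise}, couples $\nu$ to $\mu_{s_1}^{\otimes N}$ with $\E|\Phi_\alpha(x)-W_\alpha(x)|^2\le C/N$. This gives the rate $N^{-1/2}$ for $\widehat\nu$ uniformly in $L$, and hence for every state.
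\end{proof}

\section{Coexistence of phases at finite $N$}\label{sec:coex}

Let $q\ge2$. The \emph{type} of a unit square is the label that occupies the largest area in it; ties again go to the smaller index. Let $X_i$ be the fraction of the unit squares of $\T_L$ that have type $i$. We first show that one type dominates the torus. We then adjust the coefficients so that all types are equally likely.

\begin{lemma}\label{peierls}
There is $\delta_1>0$ such that the following holds for all large $N$ and all $P'\in\cP$ with $|P'-P|\le\delta_1$. Under $\nu_{P',N,L}$, any two unit squares have different types with probability at most $e^{-\delta_1N}$.
\end{lemma}

\begin{proof}
Call a domino, that is, a pair of adjacent unit squares, \emph{bad} if its squares have different types. Every domino belongs to one of four tilings of $\T_L$ by translates of a single domino. Fix one of these tilings, and let $A$ be the event that all its dominoes are bad.

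The type of a square occupies an area at least $1/q$ in it. So in a bad domino $B\cup B'$, the set of $(x,x')\in B\times B'$ with $\ell(x)\ne\ell(x')$ has measure at least $q^{-2}$. Consequently $D(S)\ge C^{-1}$ on $A$. If $A$ had probability at least $e^{-\delta_1NL^2}$, Theorem~\ref{main}(b) would give $C^{-1}\le C\delta_1^\gamma$. We fix $\delta_1\le\delta_0$ so small that this is false. Thus $A$ has probability less than $e^{-\delta_1NL^2}$.

By Theorem~\ref{chess}, any $k$ given dominoes of one tiling are all bad with probability at most $e^{-2\delta_1Nk}$. Among $k$ arbitrary dominoes at least $k/4$ belong to one tiling. So they are all bad with probability at most $e^{-\delta_1Nk/2}$.

Suppose that $B$ and $B'$ have different types. The boundary of the union of all squares with the type of $B$ is a union of edge-disjoint simple lattice cycles. Each of its edges is the middle edge of a bad domino. A path of adjacent squares from $B$ to $B'$ crosses one of these cycles an odd number of times. Either that cycle is not contractible and has length at least $L$, or it bounds a disc containing exactly one of $B$ and $B'$. There are at most $L^24^k$ cycles of length $k$, and at most $k4^k$ of them bound a disc containing a given square. The probability in question is therefore at most
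\[
2\sum_{k\ge4}k4^ke^{-\delta_1Nk/2}+L^2\sum_{k\ge L}4^ke^{-\delta_1Nk/2},
\]
which is at most $e^{-\delta_1N}$ for large $N$.
\end{proof}

Let $Q_1,\dots,Q_q$ be the polynomials of degree $q-1<n$ with $Q_i(r_k)=\mathbf 1_{i=k}$. Put $\eta=\ve_N^{1/2}$, so that $\eta^{\gamma/2}=N^{-\theta}$. For $t$ in the simplex $\Sigma=\{t\in[0,\infty)^q:\sum_it_i=\eta\}$, let
\[
P_t=P-\sum_it_iQ_i,\qquad \nu_t=\nu_{P_t,N,L}.
\]
In a unit square $B$, the area on which $\ell$ differs from the type is at most $q\int_B\int_B\mathbf 1_{\ell(x)\ne\ell(x')}\,dx\,dx'$. Hence $|p_i(\nu)-\E_\nu X_i|\le C\,\E_\nu D(S)$. Now let $\nu$ be $\nu_t$ conditioned on an event of probability at least $1/(2q)$. Theorem~\ref{main}(b), with $\delta$ a constant multiple of $\eta$, gives
\begin{equation}\label{types}
\Big|\av{\wick Q}_\nu-\sum_iQ(r_i)\,\E_\nu X_i\Big|\le C|Q|\eta^\gamma\qquad(\deg Q<n).
\end{equation}

\begin{lemma}\label{tuning}
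For all large $N$ and every $L$ there is $t_L\in\Sigma$ such that each of the events $A_i=\{X_i\ge1-1/N\}$ has probability at least $1/(2q)$ under $\nu_{t_L}$.
\end{lemma}

\begin{proof}
Let $t\in\Sigma$ and $t_*=\max_it_i\ge\eta/q$. Lemma~\ref{change} gives $f_{N,L}(P_t)\le\min U-t_*+C/N$. On the other hand, Theorem~\ref{main}(a) and \eqref{types} give
\[
f_{N,L}(P_t)=F_P(\nu_t)-\sum_it_i\av{\wick{Q_i}}_{\nu_t}\ge\min U-\sum_it_i\,\E_{\nu_t}X_i-C\ve_N-C\eta^{1+\gamma}.
\]
If $t_k=0$, the last sum is at most $t_*(1-\E_{\nu_t}X_k)$. It follows that
\[
\E_{\nu_t}X_k\le C(\eta+\eta^\gamma)<1/q
\]
for large $N$.

The sets $K_i=\{t\in\Sigma:\E_{\nu_t}X_i\ge1/q\}$ are closed. Since $\sum_iX_i=1$, every $t$ lies in some $K_i$, and we have just shown that then $t_i>0$. So each face of $\Sigma$ is covered by the sets $K_i$ indexed by its vertices. The Knaster--Kuratowski--Mazurkiewicz lemma \cite{KKM} states that closed sets with this property have a common point. Call it $t_L$.

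By Lemma~\ref{peierls}, $\E[X_i(1-X_i)]\le e^{-\delta_1N}$ under $\nu_{t_L}$. So the event $\{1/N<X_i<1-1/N\}$ has probability at most $2Ne^{-\delta_1N}$. Therefore
\[
1/q\le\E X_i\le1/N+2Ne^{-\delta_1N}+\nu_{t_L}(A_i),
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Fix a large $N$. From the sequence of volumes that defines $f_N$, extract a subsequence along which $t_L$ converges to some $t$, and put $P_N=P_t$. This polynomial has the stated form.

Use $\nu_{t_L}(\,\cdot\,|A_i)$ as a trial measure in \eqref{gibbs}. By \eqref{types}, for $\deg Q<n$ and every $u\in\R$,
\begin{equation}\label{trial}
f_{N,L}(P_{t_L}+uQ)\le f_{N,L}(P_{t_L})+uQ(r_i)+C|u||Q|\eta^\gamma+\frac{\log(2q)}{NL^2}.
\end{equation}

\textsc{First step}: the states. Let $P'=P_{t_L}-Q_i/L$ and $\nu'=\nu_{P',N,L}$. By \eqref{gibbs},
\[
f_{N,L}(P_{t_L})\le F_{P_{t_L}}(\nu')=f_{N,L}(P')+L^{-1}\av{\wick{Q_i}}_{\nu'} .
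\]
Combining this with \eqref{trial} for $Q=Q_i$ and $u=-1/L$ gives $\av{\wick{Q_i}}_{\nu'}\ge1-C\eta^\gamma$. Since $|P'-P|\le C\eta$, Theorem~\ref{main}(b) now gives $p_i(\nu')\ge1-C\eta^\gamma$.

As $L\to\infty$ we have $P'\to P_N$. By Lemma~\ref{moments}, a subsequence of the measures $\nu'$ converges to a state $\nu^{(i)}\in\cG_N(P_N)$. Lemma~\ref{gaussapprox} gives the estimate in (i). The numbers $s_i$ are distinct, so the $q$ states are distinct for large $N$.

\textsc{Second step}: the free energy. Take $Q(r)=r$ in \eqref{trial} and let $L\to\infty$, using the locally uniform convergence of $f_{N,L}$. The concave function $u\mapsto f_N(P_N+ur)$ then has right derivative at most $r_1+C\eta^\gamma$ at $0$, and left derivative at least $r_q-C\eta^\gamma$.

For $|u|\le\eta$, the derivative of $u\mapsto f_{N,L}(P_N+ur)$ is the mean $\av{\wick{|\vp|^2}}$ in the corresponding measure. By Theorem~\ref{main}(b) it lies in $[r_1-C\eta^\gamma,\,r_q+C\eta^\gamma]$. Letting $L\to\infty$ gives the opposite bounds on the one-sided derivatives, and (ii) follows.
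\end{proof}

\section{Application 1: The sextic model}\label{sec:app1}

\begin{proof}[Proof of Corollary~\ref{cor1}]
The function
\[
U_P''(r)=6\lambda_3r+2\lambda_2+2\pi\omega e^{-4\pi r}
\]
is smallest where $e^{-4\pi r}=3\lambda_3/(4\pi^2\omega)$, and its minimum is $2(\lambda_2-\lambda_2^*)$. If $\lambda_2>\lambda_2^*$, then $U_P''>0$ and Theorem~\ref{thm2} applies.

If $\lambda_2<\lambda_2^*$, then $U_P$ is not convex. It is superlinear at both ends, so it has a supporting line that touches it at more than one point. Choose $\lambda_1$ so that this line is horizontal. Then $q\ge2$, and in fact $q=2$ since $q\le(n+1)/2$. In Theorem~\ref{thm3} the difference $P_N-P$ is now affine, and its constant term only shifts the free energy. So the transition occurs at a value $\lambda_1+O(N^{-\theta})$, and the jump of the derivative tends to $r_2-r_1>0$.
\end{proof}

For example, if $\lambda_2=0$, the transition occurs whenever $\lambda_3>4\pi^2e\,\omega/3$.

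\section{Application 2: Phases with prescribed masses}\label{sec:app2}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Define $r_i$ by $\ms(r_i)=m_i^2$. Let $-P$ be the Hermite interpolation polynomial, of degree at most $2q-1$, that agrees with $I$ and $I'$ at $r_1,\dots,r_q$. The coefficient of $r^{2q-1}$ in $-P$ is a divided difference, equal to $I^{(2q-1)}(\xi)/(2q-1)!$ for some $\xi$. This is negative, so $P\in\cP$ with $n=2q-1$. By the interpolation remainder formula, for each $r$ there is $\xi_r$ with
\[
U_P(r)=\frac{I^{(2q)}(\xi_r)}{(2q)!}\prod_{i=1}^q(r-r_i)^2 .
\]
Since $I^{(2q)}>0$, the minimizers of $U_P$ are exactly the $r_i$. Apply Theorem~\ref{thm3}.
\end{proof}

No effective potential of lower degree has $q$ minimizers, because $q\le(n+1)/2$.

\appendix

\section{Technical results and proofs}

\begin{proof}[Proof of Lemma~\ref{chaos}]
Put $m=b+2c\le2n$. The case $m=0$ is trivial, so let $m\ge1$.

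\textsc{First step}: second moments. Write $G(x,y)$ for the kernel of $G$, and $G_{K,J}=(\Pi_K\otimes\Pi_J)G$. An entry of $\Xi_K$ is $N^{-m/2}$ times the contraction of $\wick{W_K^{\otimes m}}$ with a tensor $e_{\alpha_1}\otimes\dots\otimes e_{\alpha_b}\otimes\mathrm{Id}^{\otimes c}$. This tensor has squared norm $N^c$, and symmetrization does not increase its norm. There are $N^b$ entries. Wick's theorem therefore gives
\begin{equation}\label{cov}
\E\big[\Xi_K(x)\cdot\Xi_J(y)\big]=\varkappa\,G_{K,J}(x,y)^m,\qquad 0\le\varkappa\le m!\,N^{-c},
\end{equation}
with $\varkappa$ independent of $K,J,x,y$.

Let $B$ be a square of level $j$, and use $L^p$ norms for the uniform probability on $B\times B$. Uniformly in $L$, for $|x-y|\le2$,
\[
0\le G(x,y)\le C\big(1+|\log|x-y||\big),\qquad |\nabla G(x,y)|\le C/|x-y| .
\]
Hence $\|G\|_{L^p}\le C_p(1+j)$ and $\|\nabla G\|_{L^1}\le C2^j$.

Let $j\le J\le K$, and let $G'$ be one of $G_{K,K}$, $G_{K,J}$, $G_{J,J}$. It is a conditional expectation of $G$ on $B\times B$, with respect to a partition at least as fine as the product partition of level $J$. Jensen's inequality and the $L^1$ Poincar\'e inequality give
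\[
\|G'\|_{L^p}\le C_p(1+j),\qquad \|G-G'\|_{L^1}\le2\|G-G_{J,J}\|_{L^1}\le C2^{j-J}.
\]
Interpolation between $L^1$ and $L^4$ yields $\|G-G'\|_{L^2}\le C(1+j)2^{(j-J)/3}$. By H\"older's inequality,
\[
\|G^m-G'^m\|_{L^1}\le C(1+j)^m2^{(j-J)/3}.
\]
Averaging \eqref{cov} over $B\times B$, we obtain
\[
\E|\Pi_j\Xi_K(x)|^2\le CN^{-c}(1+j)^m,\qquad
\E|\Pi_j(\Xi_K-\Xi_J)(x)|^2\le CN^{-c}(1+j)^m2^{(j-J)/3}.
\]
So $\E X^2\le N^{-c}$ if the constant in $\beta_j$ is large enough.

\textsc{Second step}: concentration. By hypercontractivity all moments of $X$ are bounded. By Cauchy--Schwarz it suffices to show $\mathbb P(X>2)\le CN^{-2}$. For $c\ge1$ this follows from $\E X^4\le CN^{-2c}$.

Let $c=0$. Let $Y_\alpha$ be the contribution to $X^2$ of the entries whose multi-index contains $\alpha$. Then $X^2-Y_\alpha$ does not depend on $W_\alpha$, and $\sum_\alpha Y_\alpha\le bX^2$. By symmetry $\E Y_\alpha\le b/N$, and by hypercontractivity $\E Y_\alpha^2\le CN^{-2}$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} gives
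\[
\operatorname{Var}(X^2)\le\sum_\alpha\E Y_\alpha^2\le C/N .
\]
Hypercontractivity once more gives $\E(X^2-\E X^2)^4\le CN^{-2}$. Since $\E X^2\le1$, Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{GT}]
\textsc{First step}: Symanzik's loop formula \cite{Sy}. Put $v=s-\omega$. Let $p_t$ be the kernel of $e^{t\Delta}$ on $\T_L$, and let $(B_u)_{0\le u\le t}$ be the corresponding bridge from $0$ to $0$. With $A=\int_0^tv(x+B_u)\,du$,
\begin{equation}\label{loop}
\cL[s]=\frac12\int_0^\infty\frac{dt}t\,e^{-\omega t}p_t(0)\int_{\T_L}\E\big[e^{-A}-1+A\big]\,dx .
\end{equation}
To check this, replace $v$ by $\lambda v$. Both sides are analytic in $\lambda$ near $[0,1]$, since $\omega+\lambda v$ is bounded below by a positive constant for $\lambda\in[0,1]$. For small $\lambda$ the left side is $\frac12\sum_{k\ge2}(-\lambda)^k\operatorname{Tr}(vG)^k/k$. The Markov property and cyclicity of the trace give
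\[
p_t(0)\int\frac{\E A^k}{k!}\,dx=\frac tk\int_{t_1+\dots+t_k=t}\operatorname{Tr}\big(ve^{t_1\Delta}\cdots ve^{t_k\Delta}\big)\,dt_1\cdots dt_{k-1}.
\]
Integrating against $e^{-\omega t}dt/t$ shows that the right side has the same series.

\textsc{Second step}: constant mass. For constant $s$ write $\cL[s]=L^2\Lambda_L(s)$. By \eqref{loop}, $\Lambda_L(\omega)=\Lambda_L'(\omega)=0$. The periodization formula for $p_t$ gives, uniformly for $s\ge\min(s_-,\omega)$,
\[
\Lambda_L''(s)=\frac12\int_0^\infty te^{-st}p_t(0)\,dt=\frac1{8\pi s}+O(e^{-L/C}).
\]
Since $L\ge N$, it follows that
\begin{equation}\label{finitesize}
|\Lambda_L(s)-\Lambda(s)|\le C(s-\omega)^2/N,\qquad |\Lambda_L'(s)-\Lambda'(s)|\le C|s-\omega|/N .
\end{equation}
The diagonal value of $(s-\Delta)^{-1}-G$ is $\int_0^\infty(e^{-st}-e^{-\omega t})p_t(0)\,dt=-2\Lambda_L'(s)$, and $-2\Lambda'(\ms(r))=r$. This proves the assertions for constant $s$.

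\textsc{Third step}: variable mass. The function $y\mapsto e^{-ty}$ has second derivative at least $t^2e^{-ts_+}$ on $[s_-,s_+]$. Jensen's inequality with its quadratic remainder gives
\[
\frac1t\int_0^te^{-ts(x+B_u)}\,du-e^{-\omega t-A}\ge\frac{e^{-ts_+}}4\int_0^t\!\int_0^t|s(x+B_u)-s(x+B_{u'})|^2\,du\,du' .
\]
Insert this in \eqref{loop}. After integration in $x$, the bridge disappears from the first term on the left and from the linear term $A$ in \eqref{loop}. These terms, with the constant one, add up to $\int\Lambda_L(s(x))\,dx$.

In the nonnegative remainder, keep only $t\in[1,2]$ and $u-u'\in[t/3,2t/3]$. The increment $B_u-B_{u'}$ has density $p_{u-u'}(y)\,p_{t-u+u'}(y)/p_t(0)$. The torus heat kernel dominates the planar one, so the numerator is bounded below by a positive absolute constant for $|y|\le3$. The denominator cancels the factor $p_t(0)$ in \eqref{loop}. We conclude that
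\[
\int\Lambda_L(s(x))\,dx-\cL[s]\ge L^2D(s)/C_1,
\]
with $C_1$ depending only on $s_+$. Together with \eqref{finitesize}, this proves the lemma.
\end{proof}

\end{document}
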